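\documentclass[reqno,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vor}{Vor}
\DeclareMathOperator{\Del}{Del}
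\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\prim}{prim}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\type}{type}
\DeclareMathOperator{\perf}{perf}
\DeclareMathOperator{\ext}{ext}

\title{Counting Voronoi polytopes and perfect forms by covolume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 1908, Voronoi proved that in each dimension $n$ there are finitely many types of primitive parallelohedra and finitely many perfect quadratic forms. They have been enumerated up to dimension $5$ and $9$ respectively. We study how their numbers grow with $n$.

We prove that the number of combinatorial types of primitive parallelohedra is $\exp(\frac12n^3\log n+O(n^3))$. The same estimate holds for Voronoi polytopes of arbitrary lattices and for Delaunay subdivisions. We also prove that the number of perfect forms and the number of locally optimal lattice packings are both $\exp(\Theta(n^2\log n))$, so that the upper bound of van Woerden has the right order. We count faces of convex domains invariant under $\GL_n(\Z)$ by comparing these domains with the affine sphere of the cone of positive definite matrices and by using the covolume. An explicit construction shows that the resulting bound on parallelohedra is sharp.
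\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{The enumeration of parallelohedra}

Let $Q$ be a positive definite quadratic form on $\R^n$, with value $Q[x]$ at $x$. Its \emph{Voronoi polytope} is
\[
\Vor(Q)\coloneqq\{x\in\R^n \mid Q[x]\le Q[x-v]\ \text{for all}\ v\in\Z^n\}\,.
\]
It is a \emph{parallelohedron}: its translates tile $\R^n$ face to face. The dual tiling is the \emph{Delaunay subdivision} $\Del(Q)$. A parallelohedron is \emph{primitive} if exactly $n+1$ tiles meet at each vertex. Voronoi \cite{Vor08b} proved that, up to affine maps, the primitive parallelohedra are the polytopes $\Vor(Q)$ for which $\Del(Q)$ is a triangulation. He also proved that the Delaunay subdivisions fall into finitely many classes under $\GL_n(\Z)$, called \emph{L-types}. We thus have three finite numbers
\[
\prim(n)\le\poly(n)\le\type(n)\,,
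\]
which count the combinatorial types of primitive parallelohedra, the combinatorial types of Voronoi polytopes, and the L-types. Their determination is a classical problem of the geometry of numbers and of crystallography.
\begin{itemize}
\item Fedorov found $\poly(3)=5$, and Voronoi found $\prim(n)=1,1,3$ for $n=2,3,4$.
\item Delone and Shtogrin found $\poly(4)=52$.
\item The work of Baranovskii and Ryshkov, completed by Engel and Grishukhin \cite{EG02}, gives $\prim(5)=222$.
\item Dutour Sikiri\'c, Garber, Sch\"urmann and Waldmann \cite{DGSW16} found $\poly(5)=110\,244$. We refer to their article for the history.
\item Baburin and Engel \cite{BE13} reported more than $5\cdot10^8$ primitive types in dimension $6$.
\end{itemize}
For large $n$, graphical zonotopes show that $\log\poly(n)$ grows at least like $n^2$. We know of no better lower bound in the literature, and of no upper bound of the right order. Our main result gives the growth rate of all three numbers, with its leading constant.

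\begin{maintheorem}\label{main1}
There is a constant $c>0$ such that, for all large $n$,
\[
\tfrac12n^3\log n-cn^3\le\log\prim(n)\le\log\poly(n)\le\log\type(n)\le\tfrac12n^3\log n-\tfrac12n^3+cn^2\log n\,.
\]
\end{maintheorem}

\subsection*{The enumeration of perfect forms}

Let $\min Q$ be the least value of $Q$ on $\Z^n\setminus\{0\}$, and let $\Min Q$ be the set of vectors where it is attained. The form $Q$ is \emph{perfect} if the matrices $vv^\top$, $v\in\Min Q$, span the space of symmetric matrices. It is \emph{extreme} if it is a local maximum of the density of lattice sphere packings. Extreme forms are perfect, and there are finitely many perfect forms up to scaling and $\GL_n(\Z)$ \cite{Vor08a}. We denote the numbers of classes by $\ext(n)\le\perf(n)$.

One has $\perf(8)=10\,916$ \cite{DSV07}, and $\perf(9)$ exceeds two billion \cite{DvW25}. Bacher \cite{Bac18} proved that $n^{1-\varepsilon}\le\log\perf(n)\le n^{3+\varepsilon}$ for large $n$, and van Woerden \cite{vW20} improved the upper bound to $O(n^2\log n)$. The lower bounds on $\perf(n)$ known to us are at most exponential. We show that $n^2\log n$ is the true order, even for extreme forms. Let $\tau_n$ be the largest cardinality of $\Min Q$ in dimension $n$, that is, the lattice kissing number.

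\begin{maintheorem}\label{main2}
There is a constant $c>0$ such that, for all large $n$,
\[
\tfrac12n^2\log n-cn^2\le\log\ext(n)\le\log\perf(n)\le\tfrac54n^2\log n+cn^2\,.
\]
Moreover, $\log\perf(n)\ge\frac34n^2\log n-\frac14n^2\log\log\tau_n-cn^2$.
\end{maintheorem}

\begin{remark*}
We do not determine the leading constant in Theorem~\ref{main2}. As $\tau_n<2^{n+1}$, its last inequality always gives the constant $1/2$. It would give $3/4$ if $\log\tau_n=n^{o(1)}$.
\end{remark*}

\subsection*{Invariant convex domains and their covolume}

Our point of view comes from the work of Ablondi \cite{Abl26} on the affine Minkowski problem, which extends that of Bonsante and Fillastre \cite{BF17} (see also \cite{Fox26}). There, one studies convex domains having a given recession cone $\C$ and invariant under a volume preserving group. The Cheng--Yau affine sphere of $\C$ plays the role of the unit sphere. The role of the volume is played by the \emph{covolume}, the volume of the complement of the domain in the quotient.

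We apply this to the cone of positive definite matrices and to $\GL_n(\Z)$. This action is not cocompact, so we use the method of \cite{Abl26} and none of its theorems. Perfect forms and L-types correspond to faces of two invariant domains with integral vertices. These faces lie below explicit multiples of the affine sphere, whose covolume was computed by Minkowski. This gives both upper bounds and the last inequality of Theorem~\ref{main2}. The other two lower bounds come from explicit constructions.

Several ingredients are older. The first domain is Voronoi's polyhedron, and van Woerden's proof \cite{vW20} already compares volumes of its cones, although not in the quotient. The second domain is a periodic version of the secondary polytope of Gelfand, Kapranov and Zelevinsky \cite{GKZ94}, as in the work of Alexeev \cite{Ale02}. Two devices come from the enumeration of threshold functions: encoding an object by integral moments is due to Chow \cite{Cho61}, and counting chambers one coordinate at a time is the method of Muroga \cite{Mur65}. Our main new construction turns the chambers of a very large hyperplane arrangement into distinct parallelohedra, at the cost of only $O(\log n)$ extra dimensions.

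\subsection*{Relation to moduli of abelian varieties}

The two theories of Voronoi define two toroidal compactifications of the moduli space $\mathcal A_n$ of principally polarised abelian varieties \cite{Nam80,Ale02}. Their zero-dimensional strata correspond to the classes of perfect forms and of Delaunay triangulations respectively. The first Voronoi compactification therefore has $\exp(\Theta(n^2\log n))$ such strata, and the second has $\exp(\frac12n^3\log n+O(n^3))$.

\subsection*{Organisation of the article}

Section~\ref{sec setting} fixes the notation. In Section~\ref{sec covolume}, we use the covolume to count integral points below the affine sphere. Section~\ref{sec perfect} contains the bounds on $\perf(n)$. We prove the upper bound of Theorem~\ref{main1} in Section~\ref{sec secondary} and its lower bound in Section~\ref{sec construction}. Appendix~\ref{app extreme} gives the elementary lower bound on $\ext(n)$.

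\section{Setting and invariant domains}\label{sec setting}

\subsection{Setting of the article}

Let $n\ge2$ and $N\coloneqq n(n+1)/2$. All implied constants are absolute. Let $\V$ be the $N$-dimensional space of real symmetric $n\times n$ matrices, $\Lambda\subset\V$ the lattice of integral matrices, and $\vol$ the Lebesgue measure in the coordinates $(X_{ij})_{i\le j}$. A fundamental domain of $\Lambda$ has volume $1$. We identify $\V$ with its dual by $\langle Q,X\rangle\coloneqq\tr(QX)$, so that $Q[v]=\langle Q,vv^\top\rangle$.

Let $\C\subset\V$ be the open cone of positive definite matrices. For $X\in\C$, set $\delta(X)\coloneqq(\det X)^{1/n}$. We write $X\le Y$ if $Y-X\in\overline\C$, and $[X,Y]$ for the corresponding order interval. For $g\in\GL_n(\R)$, the map $X\mapsto gXg^\top$ multiplies volumes by $|\det g|^{n+1}$. Hence
\begin{equation}\label{eq interval}
\vol[0,X]=\beta\,\delta(X)^N\,,\qquad\text{where }\beta\coloneqq\vol[0,I]\,.
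\end{equation}

The group $\Gamma\coloneqq\GL_n(\Z)/\{\pm I\}$ acts on points by $X\mapsto gXg^\top$, and dually on forms by $Q\mapsto g^{-\top}Qg^{-1}$. It preserves $\Lambda$, $\vol$ and $\delta$. Its action on $\C$ is proper, and free outside a null set. A finite subgroup of $\GL_n(\Z)$ injects into $\GL_n(\Z/3\Z)$, so the stabiliser of a point of $\C$ has order at most $3^{n^2}$.

\subsection{Invariant domains and the affine sphere}

\begin{definition}[Invariant $\C$-convex domain]
An \emph{invariant $\C$-convex domain} is a non-empty $\Gamma$-invariant open convex set $K\subseteq\C$ such that $K+\C=K$. Its \emph{support function} is $h_K(Q)\coloneqq\inf_{X\in K}\langle Q,X\rangle$, for $Q\in\C$.
\end{definition}

The basic example is $\{\delta>1\}$. Its boundary $\Sigma\coloneqq\{\delta=1\}$ is, up to a homothety, the Cheng--Yau affine sphere of $\C$. Its support function is $n\delta$, by the inequality of arithmetic and geometric means:
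\begin{equation}\label{eq amgm}
\langle Q,X\rangle\ge n\,\delta(Q)\,\delta(X)\qquad(Q,X\in\C)\,.
\end{equation}
We shall also use the following form of Minkowski's convex body theorem:
\begin{equation}\label{eq hermite}
\min Q\le n\,\delta(Q)\,.
\end{equation}

\section{The covolume}\label{sec covolume}

\subsection{Covolume of the affine sphere}

Fix a Borel fundamental domain $\mathcal F$ for the action of $\Gamma$ on $\C$.

\begin{definition}[Covolume]
The \emph{covolume} of an invariant $\C$-convex domain $K$ is $\covol(K)\coloneqq\vol(\mathcal F\setminus K)$.
\end{definition}

Let $\kappa_k$ be the volume of the unit ball of $\R^k$.

\begin{theorem}[Minkowski \cite{Min05}]\label{theo Minkowski}
For $r>0$, the covolume of $\{\delta>r\}$ is $\omega_nr^N$, where
\[
\omega_n=\frac2{n+1}\prod_{k=2}^n\frac{2\zeta(k)}{k\kappa_k}\,.
\]
\end{theorem}

As $\log\kappa_k=-\frac k2\log k+O(k)$, we get
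\begin{equation}\label{eq omega}
\log\omega_n=\tfrac14n^2\log n+O(n^2)\,.
\end{equation}

We pass from volumes to numbers of orbits by unfolding. Let $\mathcal A$ be a countable $\Gamma$-set with finite stabilisers $\Gamma_\alpha$. Let $(f_\alpha)_{\alpha\in\mathcal A}$ be non-negative Borel functions on $\C$ such that $f_{\gamma\alpha}=f_\alpha\circ\gamma^{-1}$. Cutting $\C$ into the translates of $\mathcal F$ gives
\begin{equation}\label{eq unfold}
\sum_{\alpha\in\mathcal A/\Gamma}\frac1{|\Gamma_\alpha|}\int_\C f_\alpha=\int_{\mathcal F}\,\sum_{\alpha\in\mathcal A}f_\alpha\,.
\end{equation}

\subsection{Integral points below the affine sphere}

We need a bound which is uniform in the dimension.

\begin{proposition}\label{prop points}
For $r>0$, the number of $\Gamma$-orbits of points $X\in\Lambda\cap\C$ with $\delta(X)\le r$ is at most $3^{n^2}(8n^4r)^N\omega_n$.
\end{proposition}

We start with a count inside one order interval.

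\begin{lemma}\label{lem interval}
Let $Y\in\C$ satisfy $\min Y\ge1$. Then $[0,Y]$ contains at most $(2n^4)^N\vol[0,Y]$ points of $\Lambda$.
\end{lemma}

\begin{proof}
Banaszczyk's transference theorem \cite{Ban93} states that the successive minima of a lattice $L$ of rank $n$ and of its dual satisfy $\lambda_1(L)\lambda_n(L^*)\le n$. So there are linearly independent $u_1,\dots,u_n\in\Z^n$ with $Y^{-1}[u_i]\le n^2$, that is, with $u_iu_i^\top\le n^2Y$. The $N$ matrices $u_iu_i^\top$ and $u_iu_j^\top+u_ju_i^\top$ ($i<j$) are linearly independent elements of $\Lambda$. They lie in $[-2n^2Y,2n^2Y]$, because
\[
\pm(u_iu_j^\top+u_ju_i^\top)\le u_iu_i^\top+u_ju_j^\top\,.
\]
Their combinations with coefficients in $[-\frac12,\frac12]$ form a parallelepiped which lies in $[-Nn^2Y,Nn^2Y]$ and contains a Borel fundamental domain $B$ of $\Lambda$. The sets $X+B$, for $X\in\Lambda\cap[0,Y]$, are disjoint, have volume $1$, and lie in $[-Nn^2Y,(1+Nn^2)Y]$. This interval has volume $(1+2Nn^2)^N\vol[0,Y]$, and $1+2Nn^2\le2n^4$.
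\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop points}]
Let $\mathcal A$ be the set of points in the statement. For $X\in\mathcal A$, let $f_X$ be the indicator function of $[X,2X]$ divided by $\vol[0,X]$. It has integral $1$.

Suppose that $f_X(Y)\ne0$. Then $Y/2\le X\le Y$. Thus $\delta(Y)\le2r$ and $\min Y\ge\min X\ge1$, while $f_X(Y)\le2^N/\vol[0,Y]$ by \eqref{eq interval}. By Lemma~\ref{lem interval}, the function $\sum_Xf_X$ is at most $(4n^4)^N$, and it vanishes on $\{\delta>2r\}$. Now \eqref{eq unfold} and Theorem~\ref{theo Minkowski} give
\[
3^{-n^2}\,|\mathcal A/\Gamma|\le(4n^4)^N(2r)^N\omega_n\,.\qedhere
\]
\end{proof}

\section{The number of perfect forms}\label{sec perfect}

\subsection{Covolume of Voronoi's polyhedron}

Consider the invariant $\C$-convex domain
\[
K_{\mathrm I}\coloneqq\operatorname{int}\{X\in\C\mid\langle Q,X\rangle\ge\min Q\ \text{for all}\ Q\in\C\}\,.
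\]

\begin{proposition}\label{prop covol KI}
We have $\frac12\,40^{-N}\omega_n\le\covol(K_{\mathrm I})\le\omega_n$.
\end{proposition}

\begin{proof}
By \eqref{eq amgm} and \eqref{eq hermite}, $K_{\mathrm I}$ contains $\{\delta>1\}$. This gives the upper bound.

In polar coordinates, $\vol$ induces on $\Sigma$ the $\mathrm{SL}_n(\R)$-invariant measure. We normalise it to a probability on $\Sigma/\Gamma$, which is preserved by $X\mapsto X^{-1}$. By Siegel's mean value theorem \cite{Sie45}, the expected number of $v\in\Z^n\setminus\{0\}$ with $X^{-1}[v]<n/40$ is
\[
\kappa_n(n/40)^{n/2}\le(2\pi e/40)^{n/2}\le\tfrac12\,.
\]
So $\min X^{-1}\ge n/40$ with probability at least $1/2$. For such an $X$ and for $0<r<1/40$, we have $\langle X^{-1},rX\rangle=rn<\min X^{-1}$, and thus $rX\notin K_{\mathrm I}$. This gives the lower bound.
\end{proof}

\subsection{Decomposition along the facets}

Let $\mathcal P$ be the set of perfect forms with minimum $1$. For $Q\in\mathcal P$, consider the pyramid
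\[
P_Q\coloneqq\conv\bigl(\{0\}\cup\{vv^\top\mid v\in\Min Q\}\bigr)\,.
\]
Voronoi proved that the cones $\R_+P_Q$ cover $\C$ and have disjoint interiors \cite{Vor08a}, \cite[Chapter~7]{Mar03}.

\begin{lemma}\label{lem pyramids}
We have $\covol(K_{\mathrm I})=\sum_{Q\in\mathcal P/\Gamma}\vol(P_Q)/|\Gamma_Q|$.
\end{lemma}

\begin{proof}
Write $X\in\C$ as $\sum_{v\in\Min Q}\lambda_vvv^\top$, with $Q\in\mathcal P$ and $\lambda_v\ge0$. Every $Q'\in\C$ satisfies $\langle Q',X\rangle\ge(\sum\lambda_v)\min Q'$, with equality for $Q'=Q$. Hence $\C\setminus K_{\mathrm I}$ coincides with $\bigcup_QP_Q$ up to a null set. We conclude by applying \eqref{eq unfold} to the indicator functions of the pyramids.
\end{proof}

\begin{theorem}[First part of Theorem~\ref{main2}]\label{theo perfect}
We have
\[
\tfrac34n^2\log n-\tfrac14n^2\log\log\tau_n-O(n^2)\le\log\perf(n)\le\tfrac54n^2\log n+O(n^2)\,.
\]
\end{theorem}

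\begin{proof}
The polytope $P_Q$ has dimension $N$ and its vertices are in $\Lambda$, so $\vol(P_Q)\ge1/N!$. Lemma~\ref{lem pyramids} and Proposition~\ref{prop covol KI} give
\[
\perf(n)\le3^{n^2}N!\,\omega_n\,.
\]
The upper bound follows from \eqref{eq omega} and from $\log N!=n^2\log n+O(n^2)$.

For the lower bound, we use the theorem of B\'ar\'any--F\"uredi and Carl--Pajor \cite{BF88,CP88}: the convex hull of $k\ge2$ points of the unit ball of $\R^N$ has volume at most $(c_0\sqrt{\log k}/N)^N$, where $c_0$ is an absolute constant. The map $X\mapsto Q^{1/2}XQ^{1/2}$ multiplies volumes by $\delta(Q)^N$, which is at least $n^{-N}$ by \eqref{eq hermite}. It sends the vertices of $P_Q$, of which there are at most $\tau_n$, into the ball $\{\sum_{i\le j}X_{ij}^2\le1\}$. Thus $\vol(P_Q)\le(c_0n\sqrt{\log\tau_n}/N)^N$, and
\[
\perf(n)\ge\frac{\omega_n}2\left(\frac{n}{80\,c_0\sqrt{\log\tau_n}}\right)^{N}.
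\]
We conclude with \eqref{eq omega} and $\tau_n<2^{n+1}$.
\end{proof}

\section{The secondary domain}\label{sec secondary}

The goal of this section is the following estimate.

\begin{theorem}[Upper bound in Theorem~\ref{main1}]\label{theo upper}
We have $\type(n)\le N\,3^{n^2}\bigl(8n^5N^2\,n!\bigr)^N\omega_n$. In particular,
\[
\log\type(n)\le\tfrac12n^3\log n-\tfrac12n^3+O(n^2\log n)\,.
\]
\end{theorem}

\subsection{Delaunay subdivisions}

\begin{definition}[Delaunay cell]
Let $Q\in\C$. A \emph{cell} of $\Del(Q)$ is a non-empty set $\conv\{v\in\Z^n\mid P(v)=0\}$, where $P$ is a polynomial of degree $2$ which has quadratic part $Q$ and is non-negative on $\Z^n$.
\end{definition}

Since $P$ is strictly convex, the only integral points of a cell are its vertices. Let $\widehat Q$ be the largest convex function on $\R^n$ which coincides with $Q$ on $\Z^n$. The function $\widehat Q-Q$ is $\Z^n$-periodic. We recall some classical facts.

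\begin{proposition}[{Voronoi \cite{Vor08b}, see \cite[Chapter~4]{Sch09}}]\label{prop Voronoi}
Let $Q\in\C$.
\begin{enumerate}[label=(\alph*)]
\item The cells of $\Del(Q)$ form a $\Z^n$-periodic polytopal subdivision of $\R^n$. Those of dimension $n$ are the maximal convex sets on which $\widehat Q$ is affine.
\item\label{pt dual} There is an inclusion reversing bijection between the cells containing $0$ and the non-empty faces of $\Vor(Q)$.
\item\label{pt refine} If $Q'$ is close enough to $Q$, then $\Del(Q')$ refines $\Del(Q)$. The forms whose Delaunay subdivision is a triangulation are dense in $\C$.
\end{enumerate}
\end{proposition}

Let $\T$ be the set of Delaunay subdivisions which are triangulations. Let $\T(Q)\subset\T$ be the set of those refining $\Del(Q)$. It is non-empty by \ref{pt refine}.

\subsection{The secondary domain and its faces}

For $T\in\T$, set
\begin{equation}\label{eq XT}
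X_T\coloneqq\sum_{\sigma=[v_0,\dots,v_n]}n!\,|\sigma|\sum_{i<j}(v_i-v_j)(v_i-v_j)^\top\,,
\end{equation}
where $\sigma$ ranges over the $n$-simplices of $T$ modulo $\Z^n$, and $|\sigma|$ is the volume of $\sigma$. As $n!\,|\sigma|$ is a positive integer, $X_T\in\Lambda\cap\C$. We also have $X_{gT}=gX_Tg^\top$ for $g\in\GL_n(\Z)$.

\begin{definition}[Secondary domain]
The \emph{secondary domain} is the invariant $\C$-convex domain $K_{\mathrm{II}}\coloneqq\conv\{X_T\mid T\in\T\}+\C$. We denote its support function by $h$.
\end{definition}

Let $Q_T$ be the function which coincides with $Q$ on $\Z^n$ and is affine on each simplex of $T$. It depends linearly on $Q$.

\begin{lemma}\label{lem support}
For $Q\in\C$ and $T\in\T$, the conditions $\langle Q,X_T\rangle=h(Q)$, $Q_T=\widehat Q$ and $T\in\T(Q)$ are equivalent.
\end{lemma}

\begin{proof}
In barycentric coordinates $(t_i)$ on $\sigma=[v_0,\dots,v_n]$, we have $Q_T-Q=\sum_{i<j}t_it_j\,Q[v_i-v_j]$. The integral of $t_it_j$ over $\sigma$ is $|\sigma|/((n+1)(n+2))$. Hence
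\[
\langle Q,X_T\rangle=(n+2)!\int_{\R^n/\Z^n}(Q_T-Q)\dif x\,.
\]
By convexity of $\widehat Q$ we have $Q_T\ge\widehat Q$, with equality everywhere if and only if $T\in\T(Q)$. As $\T(Q)$ is non-empty, its elements are exactly the minimisers of $\langle Q,X_T\rangle$.
\end{proof}

The next lemma shows that the face of $K_{\mathrm{II}}$ with normal $Q$ determines $\Del(Q)$.

\begin{lemma}\label{lem determines}
If $\T(Q)\subseteq\T(Q')$, then $\Del(Q)$ refines $\Del(Q')$.
\end{lemma}

\begin{proof}
For small $\varepsilon>0$, the form $Q''\coloneqq Q-\varepsilon Q'$ is in $\C$ and $\Del(Q'')$ refines $\Del(Q)$. Take $T\in\T(Q'')\subseteq\T(Q)\subseteq\T(Q')$. By Lemma~\ref{lem support},
\[
\widehat Q=Q_T=Q''_T+\varepsilon Q'_T=\widehat{Q''}+\varepsilon\widehat{Q'}\,.
\]
On a cell of $\Del(Q)$, this sum of two convex functions is affine. So $\widehat{Q'}$ is affine on that cell.
\end{proof}

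These faces stay below a fixed multiple of the affine sphere, even when $Q$ is far in the cusp.

\begin{lemma}\label{lem below}
If $Q\in\C$ and $X\in\conv\{X_T\mid T\in\T(Q)\}$, then $\delta(X)\le nN\,n!$.
\end{lemma}

\begin{proof}
A simplex has $N$ edges, and the volumes in \eqref{eq XT} sum to $1$. So $X=\sum_vw_v\,vv^\top$, where the weights $w_v\ge0$ have sum $W\coloneqq N\,n!$, and each $v$ is the difference of two vertices $a,b$ of a cell of $\Del(Q)$.

The point where the polynomial defining this cell is minimal belongs to both $a+\Vor(Q)$ and $b+\Vor(Q)$. Hence $v$ lies in the symmetric convex body $2\Vor(Q)$, which has volume $2^n$. Any $n$ such vectors span a cross-polytope of volume $2^n|\det(v_1,\dots,v_n)|/n!$ inside this body, so $|\det(v_1,\dots,v_n)|\le n!$. By the Cauchy--Binet formula,
\[
\det X=\sum_{\{v_1,\dots,v_n\}}w_{v_1}\cdots w_{v_n}\det(v_1,\dots,v_n)^2\le\frac{W^n}{n!}\,(n!)^2\le(nW)^n\,.\qedhere
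\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo upper}]
Let $Q\in\C$. Choose $T_1,\dots,T_k\in\T(Q)$ such that the $X_{T_i}$ form an affine basis of the affine hull of $\{X_T\mid T\in\T(Q)\}$. This hull lies in a hyperplane, so $k\le N$. Set $X\coloneqq\sum_iX_{T_i}$, and call $(k,X)$ a \emph{label} of $\Del(Q)$. We have $X\in\Lambda\cap\C$, and $\delta(X)\le nN^2\,n!$ by Lemma~\ref{lem below}.

Suppose that $(k,X)$ is also a label of $\Del(Q')$. Then $\sum_i\langle Q',X_{T_i}\rangle=k\,h(Q')$. Each term is at least $h(Q')$, so each term equals $h(Q')$. It follows that $\langle Q',X_T\rangle=h(Q')$ for all $T\in\T(Q)$. By Lemmas~\ref{lem support} and~\ref{lem determines}, $\Del(Q)$ refines $\Del(Q')$. By symmetry, they are equal.

If $(k,X)$ is a label of $\Del(Q)$, then $(k,gXg^\top)$ is a label of $g\Del(Q)$. So distinct L-types have labels in distinct $\Gamma$-orbits. We conclude with Proposition~\ref{prop points}, the estimate \eqref{eq omega} and Stirling's formula.
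\end{proof}

\section{Construction of primitive parallelohedra}\label{sec construction}

We now show that the leading term of Theorem~\ref{theo upper} is attained.

\begin{theorem}[Lower bound in Theorem~\ref{main1}]\label{theo lower}
We have $\log\prim(n)\ge\frac12n^3\log n-O(n^3)$.
\end{theorem}

We first define a hyperplane arrangement with that many chambers. We then attach a Delaunay triangulation to each chamber. Finally, we check that few chambers can give the same combinatorial type.

Throughout this section, $n$ is large, $s\coloneqq\lceil\log_2n\rceil$, $m\coloneqq n-2s$ and $E\coloneqq\{0,\dots,m-1\}$. For $0\le t<s$, let $z^t\in\{0,1\}^E$ be the vector whose entry $z^t_p$ is the coefficient of $2^t$ in the binary expansion of $p$. We call $z^t_p$ the \emph{$t$-th digit} of $p$.

\subsection{An arrangement indexed by permutations}

Consider the space of real vectors $a=(a_{pq})$ indexed by the pairs $p<q$ in $E$. For $0\le t<s$ and a permutation $\pi$ of $E$, define the linear form
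\begin{equation}\label{eq forms}
f_{t,\pi}(a)\coloneqq\sum_{p<q,\ \pi(p)>\pi(q)}(z^t_p-z^t_q)\,a_{pq}\,.
\end{equation}

\begin{definition}[Admissible pair and chamber]
The pair $(t,\pi)$ is \emph{admissible} if $\pi$ preserves the $t$-th digit and the form $f_{t,\pi}$ is not identically zero. A \emph{chamber} is a connected component of the complement of the hyperplanes $\{f_{t,\pi}=0\}$, for $(t,\pi)$ admissible.
\end{definition}

\begin{proposition}\label{prop chambers}
There are at least $\exp(\frac12n^3\log n-O(n^3))$ chambers.
\end{proposition}

We use the following standard lemma.

\begin{lemma}\label{lem Muroga}
Consider a finite family of non-zero linear forms on $\R^d$. Suppose that, for each $k$, it contains $M_k$ pairwise non-proportional forms whose last non-zero coefficient is the $k$-th one. Then the kernels of the forms cut $\R^d$ into at least $\prod_k(M_k+1)$ regions.
\end{lemma}

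\begin{proof}
By induction, the forms which do not involve the last coordinate cut $\R^{d-1}$ into at least $\prod_{k<d}(M_k+1)$ regions. The $M_d$ given forms vanish on the graphs of $M_d$ distinct linear functions on $\R^{d-1}$. Each region contains a point where these functions take distinct values. The line above this point meets at least $M_d+1$ regions of $\R^d$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop chambers}]
Order the coordinates $a_{pq}$ by increasing $q-p$, breaking ties arbitrarily. Fix $i<j$ in $E$ such that $D\coloneqq j-i$ is not a power of $2$. Let $2^t$, with $t=t(D)$, be the largest power of $2$ dividing $D$. Then $t<s$, $D\ge3\cdot2^t$ and $z^t_i\ne z^t_j$.

Partition $E$ into $b$ intervals, one being $\{i,\dots,j\}$ and the others having at most $D$ elements. We can take $b\le3+m/D\le4m/D$. Consider the permutations $\pi$ which preserve each interval, preserve the $t$-th digit, and satisfy
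\[
\pi(j)=i+2^t\,,\qquad\pi(i)=i+2^{t+1}\,.
\]
These two prescribed values lie in $\{i,\dots,j\}$ and have the correct $t$-th digits. So the number of such permutations is a product of factorials of at most $2b$ integers with sum $m-2$. By the multinomial theorem, it is at least $(m-2)!/(2b)^m$.

Each such $\pi$ inverts the pair $(i,j)$, and every other pair $p<q$ that it inverts satisfies $q-p<D$. Thus $(t,\pi)$ is admissible, and the last non-zero coefficient of $f_{t,\pi}$ is that of $a_{ij}$. This coefficient does not depend on $\pi$, so two of these forms are proportional only if they are equal.

The form $f_{t,\pi}$ determines the relative order of $\pi(p)$ and $\pi(q)$ whenever $z^t_p\ne z^t_q$. Hence it determines, for each $p$, how many integers smaller than $\pi(p)$ have $t$-th digit $1-z^t_p$. This number determines the maximal interval of constant $t$-th digit which contains $\pi(p)$, and such an interval has at most $2^t$ elements. So each form comes from at most $2^{tm}$ permutations. The number $M_{ij}$ of distinct forms therefore satisfies
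\[
\log M_{ij}\ge\log\bigl((m-2)!\bigr)-m\bigl((t(D)+3)\log2+\log(m/D)\bigr)\,.
\]

Each value of $D$ is taken by at most $m$ pairs, and we have excluded at most $s$ values. Moreover, $\sum_{D<m}t(D)\le m$ and $\sum_{D<m}\log(m/D)\le m$. By Lemma~\ref{lem Muroga}, the logarithm of the number of chambers is at least
\[
\left(\binom m2-ms\right)\log\bigl((m-2)!\bigr)-O(m^3)=\tfrac12m^3\log m-O(m^3)\,.
\]
This proves the statement, since $m=n-O(\log n)$.
\end{proof}

\subsection{From chambers to Delaunay triangulations}

Write the points of $\R^n$ as $w=(x,y,y')\in\R^E\times\R^s\times\R^s$. Let $(e_p)$ and $(\eta_t)$ be the standard bases of $\R^E$ and $\R^s$, and let $\one\coloneqq\sum_pe_p$. For a permutation $\pi$ of $E$, let $\sigma_\pi$ be the $m$-simplex with vertices
\[
\Bigl(\,\sum_{\pi(p)<k}e_p\,,\,0\,,\,0\Bigr)\,,\qquad0\le k\le m\,.
\]
These simplices form Freudenthal's triangulation of $[0,1]^E$. Let $\sigma_{t,\pi}$ be the simplex obtained from $\sigma_\pi$ by adding the two vertices $(0,\eta_t,0)$ and $(\one,0,\eta_t)$. Let $\Phi_t$ be the face of the cube $[0,1]^n$ on which $y_u=y'_u=0$ for all $u\ne t$. Then $\sigma_{t,\pi}\subset\Phi_t$, and both have dimension $m+2$.

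Chambers are cones, so each of them contains a point $a$ with $|a_{pq}|<1$ for all $p<q$.

\begin{proposition}\label{prop triangulation}
For such a point $a$, there is a triangulation $T_a\in\T$ with the following properties:
\begin{enumerate}[label=(\arabic*)]
\item\label{pt cube} it refines the tiling of $\R^n$ by unit cubes,
\item\label{pt Freud} every $\sigma_\pi$ is a cell of $T_a$,
\item\label{pt test} for $(t,\pi)$ admissible, $\sigma_{t,\pi}$ is a cell of $T_a$ if and only if $f_{t,\pi}(a)>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
\noindent\textbullet\ We first define the quadratic form. Set $J_{pq}=J_{qp}\coloneqq1+a_{pq}\in(0,2)$, and
\[
G_\pi(x)\coloneqq\sum_{\pi(p)<\pi(q)}J_{pq}\,(1-x_p)\,x_q\,.
\]
On $\{0,1\}^E$, this polynomial is non-negative and vanishes exactly at the vertices of $\sigma_\pi$. Changing one coordinate changes its value by less than $2m$. Its quadratic part $-\sum_{p<q}J_{pq}x_px_q$ does not depend on $\pi$. (This is the usual way in which a submodular function induces Freudenthal's triangulation \cite{Lov83}.)

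If $\pi$ preserves the $t$-th digit, then
\begin{equation}\label{eq G and f}
G_\pi(z^t)-G_{\mathrm{id}}(z^t)=f_{t,\pi}(a)\,.
\end{equation}
Indeed, the left-hand side is affine in $a$, with linear part \eqref{eq forms}. It vanishes at $a=0$, where both terms count the pairs $k<l$ in $E$ with $z^t_k=0$ and $z^t_l=1$.

Now set
\[
F_\pi(w)\coloneqq G_\pi(x)+\sum_{t=0}^{s-1}\Bigl(2m\,y_t\sum_p(2-z^t_p)\,x_p+2m\,y'_t\sum_p(1+z^t_p)(1-x_p)-\bigl(2m^2+G_{\mathrm{id}}(z^t)\bigr)\,y_ty'_t\Bigr)\,.
\]
This is a polynomial of degree $2$, and its quadratic part $A$ does not depend on $\pi$. Let $Q_\varepsilon\coloneqq I+\varepsilon A$, and let $T_a$ be any element of $\T(Q_\varepsilon)$. We claim that it has the required properties when $\varepsilon>0$ is small enough. As $\Del(I)$ is the tiling by unit cubes, \ref{pt cube} follows from Proposition~\ref{prop Voronoi}\ref{pt refine}.

\smallskip\noindent\textbullet\ We next evaluate $F_\pi$ at the vertices of $\Phi_t$. For $(y_t,y'_t)=(0,0)$, it equals $G_\pi(x)$. For $(y_t,y'_t)=(1,0)$, it vanishes at $x=0$ and is positive elsewhere. For $(y_t,y'_t)=(0,1)$, it vanishes at $x=\one$ and is positive elsewhere. So on the vertices with $y_ty'_t=0$, the function $F_\pi$ is non-negative, and its zeros are the vertices of $\sigma_{t,\pi}$.

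For $x_p\in\{0,1\}$, we have $(2-z^t_p)x_p+(1+z^t_p)(1-x_p)=1+|x_p-z^t_p|$. Hence, for $(y_t,y'_t)=(1,1)$,
\[
F_\pi(w)=G_\pi(x)+2m\sum_p|x_p-z^t_p|-G_{\mathrm{id}}(z^t)\,.
\]
The minimum of this expression over $\{0,1\}^E$ is attained at $x=z^t$. When $(t,\pi)$ is admissible, it equals $f_{t,\pi}(a)$ by \eqref{eq G and f}.

\smallskip\noindent\textbullet\ Let $(t,\pi)$ be admissible. For $R>0$, the polynomial
\[
P(w)\coloneqq\sum_{k=1}^n(w_k^2-w_k)+\varepsilon\Bigl(F_\pi(w)+R\sum_{u\ne t}(y_u+y'_u)\Bigr)
\]
has quadratic part $Q_\varepsilon$. Its first sum vanishes on $\{0,1\}^n$. On the rest of $\Z^n$, that sum is bounded below by a positive multiple of $1+|w|^2$.

Suppose that $f_{t,\pi}(a)>0$. For $R$ large, $P$ vanishes at the vertices of $\sigma_{t,\pi}$ and is positive on the rest of $\{0,1\}^n$. For $\varepsilon$ small, it is also positive on $\Z^n\setminus\{0,1\}^n$. So $\sigma_{t,\pi}$ is a cell of $\Del(Q_\varepsilon)$. It is a simplex whose only integral points are its vertices, so it is also a cell of $T_a$. The same argument, with the last sum in $P$ taken over all $u$, proves \ref{pt Freud} for every $\pi$. There are finitely many pairs $(t,\pi)$, so one $\varepsilon$ works for all of them.

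Suppose that $f_{t,\pi}(a)<0$ and, for a contradiction, that $\sigma_{t,\pi}$ is a cell of $T_a$. Then it lies in a cell of $\Del(Q_\varepsilon)$. So some polynomial $P'$ with quadratic part $Q_\varepsilon$ is non-negative on $\Z^n$ and vanishes at the vertices of $\sigma_{t,\pi}$. The affine function $P'-P$ vanishes at these vertices, hence on $\Phi_t$. This gives $P'(z^t,\eta_t,\eta_t)=\varepsilon f_{t,\pi}(a)<0$, a contradiction. We have proved \ref{pt test}.
\end{proof}

\subsection{From triangulations to combinatorial types}

Choose one point $a$ as above in each chamber, and a form $Q_a$ with $\Del(Q_a)=T_a$. The polytope $\Vor(Q_a)$ is a primitive parallelohedron.

\begin{lemma}\label{lem types}
At most $3^{n^3+2n^2}$ chambers give a polytope $\Vor(Q_a)$ of a given combinatorial type.
\end{lemma}

\begin{proof}
Let $L_a$ be the link of $0$ in $T_a$. By Proposition~\ref{prop Voronoi}\ref{pt dual}, it is isomorphic to the boundary complex of the simplicial polytope polar to $\Vor(Q_a)$. By property~\ref{pt cube}, its vertices lie in $\{-1,0,1\}^n\setminus\{0\}$. We write $x$ for $(x,0,0)$. By property~\ref{pt Freud}, the vectors $\pm e_p$ and the non-zero elements of $\{0,1\}^E$ are vertices of $L_a$. The translation by $e_p$ sends the edge $[-e_p,0]$ to $[0,e_p]$. So it induces an isomorphism from the link of $-e_p$ in $L_a$ to the link of $e_p$ in $L_a$.

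Fix a simplicial complex $L$. For each $a$ with $L_a\simeq L$, choose an isomorphism $\varphi:L_a\to L$, and record the following data:
\begin{itemize}
\item for each of the $2m+2s$ vectors $\pm e_p$, $(0,\eta_t,0)$ and $(\one,0,\eta_t)$, its image under $\varphi$, or the fact that it is not a vertex of $L_a$,
\item for each $p\in E$, the isomorphism $\theta_p$ from the link of $\varphi(-e_p)$ to the link of $\varphi(e_p)$ which corresponds to the translation by $e_p$.
\end{itemize}
There are at most $3^{2n^2}$ possibilities for the first item. The link of a vertex of $L$ is the boundary complex of a simplicial $(n-1)$-polytope. An isomorphism between two such complexes is determined by its restriction to one maximal simplex, as one sees by moving to adjacent ones. So there are then at most $3^{n^2}$ possibilities for each $\theta_p$. In total, the data take at most $3^{n^3+2n^2}$ values.

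It remains to see that the data determine the chamber. Let $x\in\{0,1\}^E$ have at least two non-zero entries, with $x_p=1$. The points $0$, $e_p$ and $x$ are vertices of some $\sigma_\pi$, so $x$ is in the link of $e_p$ in $L_a$. Thus $\varphi(x)=\theta_p(\varphi(x-e_p))$. By induction, the data determine $\varphi$ on $\{0,1\}^E\setminus\{0\}$.

The simplex $\sigma_{t,\pi}$ has $0$ as a vertex. It is a cell of $T_a$ if and only if its other vertices belong to $L_a$ and their images span a simplex of $L$. This can now be read from the data. By property~\ref{pt test}, so can the sign of $f_{t,\pi}(a)$ for every admissible pair.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo lower}]
Divide the bound of Proposition~\ref{prop chambers} by that of Lemma~\ref{lem types}.
\end{proof}

Theorems~\ref{theo upper} and~\ref{theo lower} together prove Theorem~\ref{main1}.

\appendix

\section{The number of extreme forms}\label{app extreme}

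This appendix completes the proof of Theorem~\ref{main2}. We apply the averaging argument behind the Minkowski--Hlawka theorem (see \cite{Loe97}) to the lattices containing a root lattice. By Voronoi's criterion, a lattice is extreme if and only if it is perfect and eutactic, and both properties depend only on its set of minimal vectors. The root lattice $A_n$ is extreme. We refer to \cite[Chapters~3 and~4]{Mar03} for these facts.

\begin{proposition}[Second part of Theorem~\ref{main2}]
We have $\log\ext(n)\ge\frac12n^2\log n-O(n^2)$.
\end{proposition}

\begin{proof}
Let $n$ be large. The lattice $A_n\subset\R^n$ is generated by its roots, which have length $\sqrt2$. Its determinant is at least $1$, its covering radius is at most $n$, and it has $2(n+1)!$ automorphisms. By Bertrand's postulate, there is a prime $\ell$ with
\[
\frac1{8\cdot2^n\kappa_n}\le\ell\le\frac1{2\cdot2^n\kappa_n}\,.
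\]
It satisfies $\log\ell=\frac12n\log n-O(n)$, and in particular $\ell\ge2n$.

The lattices containing $A_n$ with index $\ell$ correspond to the lines of $\ell^{-1}A_n/A_n$. There are at least $\ell^{n-1}$ of them, and each vector of $\ell^{-1}A_n\setminus A_n$ lies in exactly one. The Voronoi cells of the points of $\ell^{-1}A_n$ of length at most $\sqrt2$ lie in the ball of radius $\sqrt2+n/\ell\le2$. So the number of these points is at most $\ell^n2^n\kappa_n\le\ell^{n-1}/2$.

Hence at least $\ell^{n-1}/2$ of our lattices have the roots of $A_n$ as their only minimal vectors. They are all extreme. A similarity between two of them permutes the roots, so it is an automorphism of $A_n$. Therefore
\[
\ext(n)\ge\frac{\ell^{n-1}}{4\,(n+1)!}\,.\qedhere
\]
\end{proof}

\end{document}
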